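\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{Periodic Kazhdan groups with null boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\proof{\medskip\noindent{\bf Proof: }}
\def\remark{\bigskip\noindent{\bf Remark: }}
\def\eproof{$\Box$ \bigskip}
\def\Prob{{\rm Prob}}
\def\EE{{\bf E}}

\begin{document}
\maketitle

\section*{Introduction}

Let $G$ be a countable group of homeomorphisms of a compact metrizable space $X$, and let $A_+,A_-\subset X$ be disjoint closed sets. A set $I\subset G$ is {\em independent} for this pair if
$$\bigcap_{g\in J} gA_{\epsilon(g)}\neq\emptyset$$
for every finite $J\subset I$ and every choice of signs $\epsilon$. The action is {\em tame} if no pair has an infinite independent set. It is {\em null} if, for each pair, the independent sets have bounded size. These agree with the usual definitions by enveloping semigroups and sequence entropy \cite{KL}. A {\em boundary} of $G$ is a minimal strongly proximal compact $G$-space.

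The following alternative was conjectured by Ghys and proved by Margulis \cite{Ma} for the circle. It was extended to dendrites in \cite{DM}. For regular curves, which are the continua with a basis of open sets having finite boundary, see \cite[Theorem 7.6]{SWY} and the work of Xu cited there.

\bigskip
\noindent{\bf Theorem: }{\em A group acting on a regular curve either preserves a probability measure or contains a nonabelian free subgroup.}
\bigskip

Every action on a regular curve is null \cite{GM}, and tame minimal actions have a restrictive structure theory \cite{G2}. This raises the question whether tameness alone implies the alternative.

There is a parallel question about compactifications. Let $X$ be a compactification of $G$ to which left translations extend. It is {\em small at infinity} if $x_k\to\xi\in X\setminus G$ implies $x_kg\to\xi$ for all $g\in G$. The action is {\em amenable} if there are continuous maps $m_j:X\to\Prob(G)$ such that $\sup_x\|m_j(gx)-g\,m_j(x)\|_1\to0$ for all $g$. A group having a compactification with both properties is {\em bi-exact}, and its von Neumann algebra is solid (\cite{Oz}, \cite[Chapter 15]{BO}). Hyperbolic groups are bi-exact, and so are finitely generated $C'(1/33)$ groups \cite{Oy}. Must a nonamenable bi-exact group contain a nonabelian free subgroup?

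We know of no published answer to either question. We show that both answers are negative, even when the hypotheses are imposed together and even for groups with property (T). In fact there is a counterexample among the quotients of any non-elementary hyperbolic group.

\bigskip
\noindent{\bf Theorem I: }{\em Every non-elementary hyperbolic group $\Gamma$ has an infinite periodic quotient $G$ with a metrizable equivariant compactification $X$ such that:
\begin{enumerate}
\item $G$ preserves no probability measure on $X$.
\item The actions of $G$ on $X$ and on $\Prob(X)$ are null.
\item The action of $G$ on $X$ is amenable.
\item $X$ is small at infinity.
\end{enumerate}}

\remark The existence of infinite periodic quotients of $\Gamma$ is due to Gromov, Olshanskii and Delzant \cite{Gr,Ol,De}. Our group is obtained by their method of killing large powers one at a time; what is new is the space $X$. The closest earlier result that we know concerns proper proximality, a weakening of bi-exactness for nonamenable groups. It holds when the first $\ell^2$-Betti number is positive \cite{Di}, and hence for the periodic groups of \cite{Os2}. Such groups never have property (T).

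\bigskip

Theorem I also produces a boundary. Let $Q$ be a minimal nonempty closed convex invariant subset of $\Prob(X)$, and let $B$ be the closure of its set of extreme points. Then $B$ is a boundary \cite[III.2.3]{G1}, and it is not a point by conclusion 1. It is null by conclusion 2. It is amenable, as one sees by integrating the maps $m_j$. Finally, property (T) passes to quotients. Taking for $\Gamma$ a cocompact lattice in $Sp(2,1)$ gives:

\medskip
\noindent{\bf Corollary: }{\sl There is an infinite periodic group with property (T) which is bi-exact, has a solid von Neumann algebra, and has a nontrivial boundary on which its action is null and amenable.}

\section{Proof of Theorem I}

We derive Theorem I from a result that transfers functions from a hyperbolic group to its quotients. Some notation is needed first.

Write $(x|y)_o$ for the Gromov product, and give ${\bf R}^d$ the $\ell^1$ norm. Let $H$ be a hyperbolic group with a finite symmetric generating set $S$. Call $f:H\to{\bf R}^d$ {\em regular} if it extends continuously to $H\cup\partial H$. By compactness, for a regular $f$ and every $\eta>0$ there is an $R$ such that
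\begin{equation}\label{e=mod}
(x|y)_1\geq R\quad\Longrightarrow\quad\|f(x)-f(y)\|\leq\eta .
\end{equation}

\bigskip
\noindent{\bf Theorem II: }{\em Let $\Delta\subset{\bf R}^d$ be compact and convex, and let $f:H\to\Delta$ be regular. Let $w\in H$, $m\in{\bf N}$ and $\eta>0$. Then there are an epimorphism $\pi:H\to\bar H$ onto a hyperbolic group, with $\pi(w)$ of finite order, and a regular map $\bar f:\bar H\to\Delta$, with the following properties.
\begin{itemize}
\item[(a)] For every $x\in\bar H$ there is a random element $y\in\pi^{-1}(x)$ such that
$$\|\bar f(\pi(u)x\pi(v))-\EE f(uyv)\|\leq\eta\qquad\hbox{for all }u,v\in S\cup\{1\}.$$
\item[(b)] For every $A\subset\bar H$ with $\#A\leq m$ there is a random section $\sigma:A\to H$ of $\pi$ such that
$$\|\bar f(a^{-1}b)-\EE f(\sigma(a)^{-1}\sigma(b))\|\leq\eta\qquad\hbox{for all }a,b\in A.$$
\end{itemize}}

\medskip

No bound on the diameter of $A$ is assumed in (b). To use this, we measure independence by a quantity that does not increase under averaging. If a group $G$ acts on a set $Z$ and $\varphi:Z\to{\bf R}$ is bounded, put
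$$R_n(\varphi)=\sup_{a_1,\ldots,a_n\in G}\ \EE_\epsilon\ \sup_{z\in Z}\ \frac1n\sum_{j=1}^n\epsilon_j\varphi(a_j^{-1}z),$$
where the $\epsilon_j$ are independent uniform signs. We need two standard facts about these Rademacher averages \cite{BLM}. For a finite $T\subset[-b,b]^n$,
\begin{equation}\label{e=massart}
\EE_\epsilon\max_{t\in T}\frac1n\sum_j\epsilon_jt_j\leq b\sqrt{\frac{2\log\#T}{n}} .
\end{equation}
For a bounded $T\subset{\bf R}^n$, the contraction principle of Ledoux and Talagrand gives $\EE\sup_T\sum\epsilon_j|t_j|\leq\EE\sup_T\sum\epsilon_jt_j$. In particular $R_n(|\varphi|)\leq R_n(\varphi)$.

\begin{lemma}\label{L=hyp}
If $\varphi:H\to{\bf R}$ is regular, then $R_n(\varphi)\to0$.
\end{lemma}

\proof Fix $\eta$ and take $R$ as in (\ref{e=mod}). By hyperbolicity there is an integer $R'$ such that $(x|y)_a\geq R$ whenever some geodesic $[x,y]$ has distance at least $R'$ from $a$. Given $a_1,\ldots,a_n$, let $V$ be the union of the closed $R'$-balls about these points. Then $\#V\leq Kn$, where $K$ is the size of one such ball.

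For $x\notin V$, let $y$ be the first vertex of $V$ on a geodesic from $x$ to $a_1$. Then $(x|y)_{a_j}\geq R$ for every $j$, so $|\varphi(a_j^{-1}x)-\varphi(a_j^{-1}y)|\leq\eta$ for every $j$. By (\ref{e=massart}),
$$R_n(\varphi)\leq\eta+\|\varphi\|_\infty\sqrt{2\log(Kn)/n}.$$
Since $\eta$ was arbitrary, the lemma follows.\eproof

\begin{lemma}\label{L=null}
Let $Z$ be a compact $G$-space and let $n_k\to\infty$. Suppose that the functions $\varphi\in C(Z)$ with $R_{n_k}(\varphi)\to0$ separate the points of $Z$. Then the actions on $Z$ and on $\Prob(Z)$ are null.
\end{lemma}

\proof Each $R_n$ is a seminorm that is bounded by the uniform norm and vanishes on constants. By the contraction principle, the functions in question form a closed vector lattice containing the constants. By the Stone--Weierstrass Theorem, this lattice is $C(Z)$.

Given disjoint closed sets $A_\pm$, choose a continuous $\varphi:Z\to[-1,1]$ equal to $\pm1$ on $A_\pm$. An independent set of size $n_k$ forces $R_{n_k}(\varphi)=1$, which is impossible for large $k$. Thus $Z$ is null.

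The function $\nu\mapsto\int\varphi\,d\nu$ on $\Prob(Z)$ has the same $R_n$ as $\varphi$. These functions separate measures, so the same argument applies to $\Prob(Z)$.\eproof

\noindent{\bf Deduction of Theorem I:} Let $S$ be a finite symmetric generating set of $\Gamma$. We use the same letter for its image in any quotient. Enumerate $\Gamma=\{\gamma_0,\gamma_1,\ldots\}$ and put $\eta_i=2^{-i}/(8\,\#S)$. We construct successive hyperbolic quotients $\Gamma=G_0\to G_1\to\cdots$, compact convex sets $\Delta^j$, regular maps
$$f_i^j:G_i\to\Delta^j\qquad(0\leq j\leq i),$$
and integers $n_0<n_1<\cdots$.

Since $\Gamma$ is non-elementary, it preserves no probability measure on $\Gamma\cup\partial\Gamma$. By the Hahn--Banach Theorem, there are regular functions $\varphi_s$ with
$$\sum_{s\in S}\bigl(\varphi_s(sx)-\varphi_s(x)\bigr)\geq2\qquad\hbox{for all }x\in\Gamma .$$
Let $f_0^0=(\varphi_s)_{s\in S}$, and let $\Delta^0\subset{\bf R}^S$ be a cube containing its values.

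Suppose that $G_i$ and $f_i=(f_i^0,\ldots,f_i^i)$ have been constructed. By Lemma~\ref{L=hyp}, choose $n_i$, larger than its predecessors, so that $R_{n_i}(\varphi)\leq2^{-i}$ for every coordinate $\varphi$ of $f_i$. Apply Theorem II to $f_i$, with $w$ the image of $\gamma_i$, $m=n_i+2^{n_i}$ and $\eta=\eta_i$. This gives $G_{i+1}$ and the maps $f_{i+1}^j$ for $j\leq i$.

It remains to define $f_j^j$ for $j=i+1$. A hyperbolic group acts amenably on its Gromov compactification \cite[Theorem 5.3.15]{BO}. After truncating and normalizing, we obtain a finite set $F_j\subset G_j$ and a regular map $f_j^j:G_j\to\Delta^j=\Prob(F_j)$ with $\|f^j_j(sx)-sf^j_j(x)\|\leq2^{-j}$ for all $x\in G_j$ and $s\in S$.

For a map $f$ on a quotient of $\Gamma$, write
$$\omega(f,r)=\sup\{\|f(xs)-f(x)\|:\ |x|\geq r,\ s\in S\}.$$
We claim that for $j\leq k\leq i$, $x\in G_i$ and $s\in S$,
\begin{align}
\sum_{t\in S}\bigl(f^0_{i}(tx)_t-f^0_{i}(x)_t\bigr)&\geq1,\label{e=div}\\
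\|f_i^j(sx)-sf_i^j(x)\|_{\ell^1(G_j)}&\leq2^{1-j}\qquad(j\geq1),\label{e=reiter}\\
\omega(f_i^j,r)&\leq\omega(f_k^j,r)+2^{-k},\label{e=small}\\
R_{n_k}(\varphi)&\leq2^{1-k}\qquad\hbox{for each coordinate $\varphi$ of $f_i^j$.}\label{e=rad}
\end{align}
By (a) and convexity, the passage from $G_l$ to $G_{l+1}$ costs at most $2\,\#S\,\eta_l$ in (\ref{e=div}) and at most $2\eta_l$ in (\ref{e=reiter}). It also costs at most $2\eta_l$ in (\ref{e=small}), because a lift of $x$ is at least as long as $x$.

For (\ref{e=rad}), let $n\leq n_l$, let $\varphi$ be a coordinate of $f_l$, and let $\bar\varphi$ be the corresponding coordinate of $f_{l+1}$. Take $a_1,\ldots,a_n\in G_{l+1}$, and any point $x_\epsilon\in G_{l+1}$ for each sign vector $\epsilon$. Applying (b) to these $n+2^n$ points gives
\begin{align*}
\EE_\epsilon\frac1n\sum_q\epsilon_q\bar\varphi(a_q^{-1}x_\epsilon)
&\leq\eta_l+\EE_\sigma\EE_\epsilon\frac1n\sum_q\epsilon_q\varphi(\sigma(a_q)^{-1}\sigma(x_\epsilon))\\
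&\leq\eta_l+R_n(\varphi).
\end{align*}
Hence $R_n(\bar\varphi)\leq R_n(\varphi)+\eta_l$. Summing the errors proves the claim.

Let $G$ be the direct limit of the $G_i$. It is periodic. Pull the maps $f_i^j$ back to $\Gamma$, and pass to a subsequence of indices $i$ along which they converge pointwise for every $j$. The limits are constant on cosets of the kernel of each $\Gamma\to G_l$, so they define maps $f^j:G\to\Delta^j$.

These maps satisfy (\ref{e=div})--(\ref{e=rad}). For (\ref{e=small}), note that an element of length at least $r$ in $G$ has length at least $r$ in every $G_i$. For (\ref{e=rad}), note that $R_n$ is lower semicontinuous under pointwise convergence. The group $G$ is infinite, since otherwise the left side of (\ref{e=div}) would sum to zero over $G$.

Let $X$ be the spectrum of the closed unital subalgebra of $\ell^\infty(G)$ generated by the left translates of the coordinates of the $f^j$ and of the function $1_{\{1\}}$. This is a metrizable equivariant compactification of $G$, and (\ref{e=div}) and (\ref{e=reiter}) hold on $X$ by continuity. We verify the four conclusions in order.

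An invariant probability measure would give the left side of (\ref{e=div}) integral zero, so there is none.

By (\ref{e=massart}), $R_n(1_{\{1\}})\leq\sqrt{2\log(n+1)/n}$. Also, $R_n$ is invariant under left translation, and it has the same value on $G$ as on $X$. So (\ref{e=rad}) and Lemma~\ref{L=null} show that $X$ and $\Prob(X)$ are null.

Pushing the measures $f^j(x)$ forward from $G_j$ to $G$ gives continuous maps $m_j:X\to\Prob(G)$. By (\ref{e=reiter}), the action is amenable.

Finally, $\omega(f_k^j,r)\to0$ as $r\to\infty$, by (\ref{e=mod}). Since $k$ is arbitrary in (\ref{e=small}), we get $\omega(f^j,r)\to0$. Thus every generator $\varphi$ of the algebra satisfies $\varphi(xs)-\varphi(x)\to0$ as $x\to\infty$, and $X$ is small at infinity.\eproof

\remark In the proof of Theorem II, the relation $w^N=1$ rolls each axis of a conjugate of $w$ into a long circle. To lift a configuration of points back to $H$, these circles must be cut. We cut each one at a uniformly distributed point, so that a given short arc is rarely affected. For a single circle, this is Karp's approximation of a cycle by random trees; see \cite{AKPW}. Here the circles overlap, and we do not claim that the cuts define a section on all of $\bar H$. Hyperbolicity lets us make do with lifting short loops and finite trees.

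\bigskip
\noindent{\bf Proof of Theorem II:} If $w$ has finite order, take $\bar H=H$ and $\bar f=f$. Otherwise, let $E$ be the maximal virtually cyclic subgroup containing $w$. It is quasiconvex and almost malnormal, so $H$ is hyperbolic relative to $E$ \cite[Theorem 7.11]{Bo}. Replace $w$ by a power such that $\langle w\rangle$ is normal in $E$, and enlarge $S$ so that $S\cap E$ generates $E$. For $N\geq1$, let
$$\pi:H\to\bar H=H/\langle\!\langle w^N\rangle\!\rangle,\qquad\bar E=\pi(E).$$
No constant introduced below depends on $N$.

Recall from \cite{GrM} the {\em cusped space} of $(\bar H,\bar E)$. It is the Cayley graph of $\bar H$ with a horoball attached along each coset $C$ of $\bar E$. The horoball has vertices $(x,k)\in C\times\{0,1,\ldots\}$, where $k$ is the {\em depth} and $(x,0)=x$. There are edges from $(x,k)$ to $(x,k+1)$, and from $(x,k)$ to $(y,k)$ when $0<d_{\bar E}(x,y)\leq2^k$. Here $d_{\bar E}$ is the word metric on $C$ defined by $S\cap E$.

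\begin{theorem}\label{T=fill} (Dehn filling)
There is a $\delta$ such that, for all large $N$:
\begin{itemize}
\item the kernel of $E\to\bar E$ is $\langle w^N\rangle$;
\item $\bar H$ is hyperbolic;
\item the cusped space of $(\bar H,\bar E)$ is $\delta$-hyperbolic.
\end{itemize}
Moreover, $\pi$ is injective on any given finite subset of $H$ once $N$ is large enough.
\end{theorem}

\proof See \cite[Theorem 1.1]{Os1} and \cite{GrM}. For the uniformity of $\delta$, see \cite[Proposition 2.3]{AGM} and \cite[Section 2]{GMS}.\eproof

In a $\delta$-hyperbolic cusped space, the part of a horoball of depth at least $L$ is convex when $L>\delta$ \cite[Lemma 3.26]{GrM}. Fix such an integer $L$. It follows that the horoballs are uniformly quasiconvex.

Let $Y$ be the Cayley graph of $H$ with edges labelled by $S\sqcup E$, and let $Y_N$ be that of $\bar H$ with edges labelled by $S\sqcup\bar E$. The map $\pi:Y\to Y_N$ is $1$-Lipschitz.

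We use the following result \cite[Proposition 2.6]{KR}. Start with a $\delta$-hyperbolic graph and a family of connected $K$-quasiconvex subgraphs, and join by an edge any two vertices lying in the same subgraph. Then the new graph is hyperbolic, and in it each old geodesic is at bounded Hausdorff distance from a new geodesic with the same endpoints. The constants depend only on $\delta$ and $K$.

Apply this to the horoballs in the cusped space. The resulting graph contains $Y_N$ isometrically, because $(x,k)\mapsto x$ is a $1$-Lipschitz retraction. Apply it also to the cosets of $E$ in the Cayley graph of $(H,S)$. After increasing $\delta$, we conclude that $Y$ and all the $Y_N$, for $N$ large, are $\delta$-hyperbolic.

The second application gives more. If $(x|y)_1$ is large in $Y$, then a word geodesic $[x,y]$ stays far from $1$ in $Y$, and hence also in the word metric. Therefore {\em (\ref{e=mod}) holds with the Gromov product of $Y$}, for a suitable $R=R(\eta)$.

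\medskip

We now define the random lifts. The group $E$ maps onto ${\bf Z}$ or the infinite dihedral group with finite kernel. So it acts properly by isometries on ${\bf R}$, and we may assume that $w$ acts as translation by $1$. Put $h(e)=e\cdot0$. For $t\notin h(E)$, the set
$$D_t=\{e\in E:\ t<h(e)<t+N\}$$
maps bijectively onto $\bar E$.

For each coset $C=a\bar E$, choose a number $t_C$ uniformly in $[0,N)$, independently of the other cosets. For $x\in C$, let $\tilde x\in D_{t_C}$ be the lift of $a^{-1}x$. For $x,y\in C$, put
$$\lambda(x,y)=\tilde x^{-1}\tilde y\in E .$$
Then
\begin{equation}\label{e=cocycle}
\pi(\lambda(x,y))=x^{-1}y,\qquad\lambda(x,y)\lambda(y,z)=\lambda(x,z).
\end{equation}
Multiplying all the lifts on the left by one element of $E$ does not change $\lambda$. Hence $\lambda$ depends only on $t_C$ modulo $N$, and changing the representative $a$ amounts to replacing $t_C$ by $\pm t_C+\hbox{const}$. It follows that the law of $\lambda$ is invariant under left translation by $\bar H$.

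Take $a=x$, and let $e\in E$. Then $\lambda(x,x\pi(e))=e$ unless $t_C+N{\bf Z}$ meets the interval between $0$ and $h(e)$. Thus
\begin{equation}\label{e=cut}
{\bf P}\bigl(\lambda(x,x\pi(e))\neq e\bigr)\leq|h(e)|/N .
\end{equation}

Let $p$ be an edge path in $Y_N$, with endpoints $p_-,p_+$ and length $|p|$. Define a random element $[p]\in H$ by multiplying, in order, the label $s$ of each $S$-edge and the element $\lambda(x,y)$ for each $\bar E$-edge from $x$ to $y$. Then
$$\pi[p]=p_-^{-1}p_+,\qquad[pq]=[p][q],\qquad[p^{-1}]=[p]^{-1},$$
and
\begin{equation}\label{e=length}
d_{Y_N}(p_-,p_+)\leq d_Y(1,[p])\leq|p| .
\end{equation}
Translating $p$ does not change the law of $[p]$.

\begin{lemma}\label{L=loop}
For every $\ell$ there is a constant $K_\ell$ such that, for all large $N$, every closed path $p$ in $Y_N$ of length at most $\ell$ satisfies ${\bf P}([p]\neq1)\leq K_\ell/N$.
\end{lemma}

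\proof Suppose that $p=p_1e_1p_2e_2p_3$, where the $\bar E$-edges $e_1=(x_1,y_1)$ and $e_2=(x_2,y_2)$ lie in the same coset. Form the closed paths $p_2\,(x_2,y_1)$ and $p_1\,(x_1,y_2)\,p_3$. Both are shorter than $p$, and their lengths add up to $|p|$. If both have value $1$, then $[p]=1$ by (\ref{e=cocycle}). By induction, we may therefore assume that distinct $\bar E$-edges of $p$ lie in distinct cosets.

Let $(a,b)$ be an $\bar E$-edge of $p$, and let $d=d_{\bar E}(a,b)$. We show that $d$ is bounded in terms of $\ell$; we may assume $d\geq1$. Form a geodesic polygon in the cusped space as follows. Replace this edge by two vertical segments of length $L$ and a geodesic $\alpha$ from $(a,L)$ to $(b,L)$. Replace every other edge of $p$ by a geodesic.

By convexity, $\alpha$ lies in the horoball over $a\bar E$. Every other side has length at most $L$ or stays boundedly close to a different horoball, so it reaches only bounded depth in this one. The polygon has at most $\ell+2$ sides, so $\alpha$ lies within $(\ell+2)\delta$ of the other sides. Its depth is therefore at most some $M=M(\ell)$. Hence
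$$2^{-M}d\leq|\alpha|\leq2\log_2d+3,$$
which bounds $d$.

So the label of each $\bar E$-edge of $p$ is $\pi(e)$ for some $e$ in a finite subset of $E$ depending only on $\ell$. By (\ref{e=cut}), outside an event of probability $K_\ell/N$, the value of $\lambda$ on each of these edges is the corresponding $e$. In that case $[p]$ is an element of $\ker\pi$ whose word length is bounded in terms of $\ell$. For large $N$ it is trivial, by Theorem~\ref{T=fill}.\eproof

Call a path $p$ a {\em $c$-geodesic} if $|p|\leq d(p_-,p_+)+c$. Its subpaths are then $c$-geodesics too.

\begin{lemma}\label{L=compare}
For every $c\geq0$ and $\theta>0$ there is an $r$ such that the following holds for all large $N$. Let $p,q$ be $c$-geodesics in $Y_N$ starting at $1$. If $p_+=q_+$ or $(p_+|q_+)_1\geq r$, then
$$\|\EE f([p])-\EE f([q])\|\leq\theta .$$
\end{lemma}

\proof By hyperbolicity and the stability of quasigeodesics, there is a $D=D(c,\delta)$ with the following property: whenever $(p_+|q_+)_1\geq r$, the initial subpaths of $p$ and $q$ of length $r$ end within $D$ of each other. Choose an integer
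$$r\geq R(\theta/2)+c+D+2\delta .$$

Suppose first that $(p_+|q_+)_1<r$. Then $p_+=q_+$, and this point is within $r$ of $1$. The closed path $pq^{-1}$ has length at most $2r+2c$. By Lemma~\ref{L=loop}, $[p]=[q]$ with probability $1-O(1/N)$.

Suppose now that $(p_+|q_+)_1\geq r$. Let $p',q'$ be the initial subpaths of length $r$, and join $p'_+$ to $q'_+$ by a path $k$ of length at most $D$. By Lemma~\ref{L=loop}, $[p'][k]=[q']$ with probability $1-O(1/N)$. On this event, (\ref{e=length}) gives the following bounds on Gromov products in $Y$:
$$([p]\,|\,[p'])_1\geq r-c,\qquad([p']\,|\,[q'])_1\geq r-c-D,\qquad([q']\,|\,[q])_1\geq r-c .$$
Hence $([p]\,|\,[q])_1\geq R(\theta/2)$, and so $\|f([p])-f([q])\|\leq\theta/2$.

In both cases the $O(1/N)$ is uniform in $p$ and $q$. Since $f$ is bounded, the lemma follows.\eproof

We also use Gromov's approximation by trees \cite{Gr}, in the following form. There is a $c=c(m,\delta)$ such that any $m$ vertices of a $\delta$-hyperbolic graph lie in a subtree $T$ all of whose arcs are $c$-geodesics.

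To see this, add the vertices one at a time, joining each new vertex $a$ by a geodesic to a nearest vertex $z$ of the current tree $T$. For $y\in T$, a geodesic $[z,y]$ stays boundedly close to $T$. It also contains a point within $d(a,z)-(a|y)_z+O(\delta)$ of $a$. By the choice of $z$, the product $(a|y)_z$ is therefore bounded in terms of $\delta$ and the current value of $c$. The new arc from $a$ to $y$ is a $(c+2(a|y)_z)$-geodesic, which completes the induction.

Fix such a $c\geq4$, put $\theta=\eta/2$, and fix $r$ and a large $N$ as in Lemma~\ref{L=compare}. For each $x\in\bar H$, choose a geodesic $p_x$ from $1$ to $x$ in $Y_N$, and set
$$g(x)=\EE f([p_x])\in\Delta .$$
By Lemma~\ref{L=compare} and translation invariance,
\begin{equation}\label{e=any}
\|g(p_-^{-1}p_+)-\EE f([p])\|\leq\theta\qquad\hbox{for every $c$-geodesic }p .
\end{equation}
The lemma also gives $\|g(x)-g(y)\|\leq\theta$ whenever $(x|y)_1\geq r$ in $Y_N$.

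The map $g$ need not be regular, so we smooth it. Since $\bar E$ is finite, $Y_N$ is a locally finite Cayley graph of $\bar H$, and its Gromov boundary is $\partial\bar H$. Cover $\bar H\cup\partial\bar H$ by finitely many nonempty open sets $U$ of two kinds: single points of $\bar H$, and sets in which any two points of $\bar H$ have Gromov product at least $r$. Choose $x_U\in U\cap\bar H$ and a subordinate partition of unity $\{\rho_U\}$, and put
$$\bar f=\sum_U\rho_U\,g(x_U).$$
This map is regular and takes values in $\Delta$, and $\|\bar f-g\|\leq\theta$ on $\bar H$. Together with (\ref{e=any}), this gives
\begin{equation}\label{e=final}
\|\bar f(p_-^{-1}p_+)-\EE f([p])\|\leq\eta\qquad\hbox{for every $c$-geodesic }p .
\end{equation}

To prove (a), let $y=[p_x]$. Extend $p_x$ by an edge labelled $u$ at the beginning and an edge labelled $v$ at the end, omitting any edge whose label is $1$. The result is a $4$-geodesic $p$ with $[p]=uyv$, and (\ref{e=final}) applies.

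To prove (b), take a subtree $T$ containing $A$ as above, and write $p_{ab}$ for its arc from $a$ to $b$. Fix $a_0\in A$ and a lift $y_0\in H$ of $a_0$, and define $\sigma(a)=y_0[p_{a_0a}]$. Then $\sigma$ is a section of $\pi$. Since $T$ is a tree, $\sigma(a)^{-1}\sigma(b)=[p_{ab}]$. Applying (\ref{e=final}) to $p_{ab}$ gives (b).\eproof

\end{document}
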